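\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\uH}{\mathbb{H}}
\newcommand{\uD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\proof}{\noindent{\em Proof.\ }}
\newcommand{\eproof}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

\begin{document}

\begin{titlepage}
\begin{center}
{\Large\bf Conformal invariance, reflection positivity\\[1mm] and the existence of the stress-energy tensor}
\end{center}
\begin{center}
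Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\noindent Two-dimensional conformal field theory (CFT) postulates a stress-energy tensor. What is proved for critical statistical models is something else: covariance under conformal maps between simply connected domains. We show that, for reflection-positive models, the second property implies the first. Under mild regularity conditions, it is enough that the boundary of one non-circular domain define a vector of finite norm. Doyon's conformal derivative is then a quantum field, and its modes form a unitary representation of the Virasoro algebra. The result applies to every nearest-neighbor spin model that has a conformally covariant scaling limit and satisfies two a priori estimates; no exact solvability is used. It gives the Ward identities with Cardy's boundary condition, a lower bound on ratios of partition functions by the conformal anomaly, and, for $c<1$, the Kac table and the null-vector equations. For models whose interfaces form a conformal loop ensemble CLE$_\kappa$, we prove that $c=(6-\kappa)(3\kappa-8)/2\kappa$. As a consequence, CLE$_\kappa$ can be reflection positive only if $\kappa$ is $4$, $4m/(m+1)$ or $4(m+1)/m$ for an integer $m$.

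\vfill
\end{titlepage}

\tableofcontents

\section{Introduction}

Conformal invariance of a critical planar model has two meanings. In probability theory, it means that the scaling limits on two simply connected domains are related by the Riemann map. In conformal field theory (CFT), it means that the fields carry a representation of the Virasoro algebra, generated by a stress-energy tensor $T$ \cite{BPZ,C84}. The quantization of exponents \cite{FQS} and the differential equations for correlation functions rest on the second meaning. The usual passage from the first to the second is an appeal to Noether's theorem. But a scaling limit has no action functional, so $T$ is in effect postulated.

Doyon \cite{D} showed that conformal covariance provides a canonical candidate for an insertion of $T$. It is a derivative with respect to conformal maps, and it has the correct analytic and transformation properties. However, unless this candidate is represented in the Hilbert space of the model, the Ward identity is only a definition, and it puts no constraint on the correlation functions. In this paper we prove that it is so represented.

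\subsection{Main idea}

Reflection positivity turns an observable $X$ supported in the unit disk into a vector of a Hilbert space. Let $\ell_2X$ be its variation under the vector field $z^3\p_z$. The conformal derivative at infinity is the functional $X\mapsto\bra\ell_2X\ket$, and we will see that everything depends on the inequality
\begin{equation}\label{key}
 |\bra \ell_2X\ket|^2\le \frac c2\,\|X\|^2 .
\end{equation}
To prove it, shrink $X$ by a factor $r$ and place it in a non-circular domain. By conformal covariance, its expectation contains a term $r^2S\bra\ell_2X\ket/6$, where $S$ is the Schwarzian derivative of the Riemann map. On the other hand, the boundary of the domain is itself a vector $B$: in a lattice model it is just the event that certain spins are frozen. Dilations form a contraction semigroup, and the spectral theorem identifies the coefficient of $r^2$ with a scalar product against a projection of $B$. This gives (\ref{key}).

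\subsection{The results}

We work both on the half-plane and on the plane, with observables that may be local fields or extended objects. Our main results are the following.

\begin{enumerate}
\item If one non-circular boundary has finite norm, then (\ref{key}) holds (Theorem \ref{thT}).
\item Inequality (\ref{key}) holds if and only if the conformal variations extend to a unitary representation of the Virasoro algebra. The best constant $c$ is the central charge (Theorem \ref{thVir}). The Ward identities, the null-vector equations and the conformal anomaly follow.
\item For nearest-neighbor spin models, finiteness of the norm follows from mixing. Hence a conformally covariant scaling limit that satisfies two a priori estimates has Virasoro symmetry (Theorem \ref{thLat}).
\item For a model whose interfaces form a CLE$_\kappa$, the central charge is
\[
 c_\kappa=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.
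\]
Reflection positivity therefore quantizes $\kappa$ (Theorems \ref{thc} and \ref{thkappa}).
\end{enumerate}

In the third result, conformal covariance of the limit is a hypothesis; we do not prove it for any new model. The quantization of $\kappa$ is an unconditional statement about CLE.

\subsection{Relations with earlier works}

{\bf Axiomatic CFT.} The theorem of L\"uscher and Mack \cite{LM} derives the Virasoro algebra from a given stress-energy tensor, and Euclidean treatments such as \cite{FFK} also assume one. M\"obius covariance and positivity do not suffice for its existence \cite{Ko}. We use the Osterwalder--Schrader construction and the method of multiple reflections \cite{GJ}. The induction in the proof of Theorem \ref{thVir} is modeled on the energy bounds of \cite{GW}. The determinant in Theorem \ref{thAn} is the known overlap of Virasoro coherent states \cite{KY,BB}; the new point is that it applies to the boundaries of a statistical model.

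{\bf Constructions in particular models.} Stress-energy tensors or Virasoro representations have been built for the Ising model and the free field \cite{CGS,HKV}, for Liouville theory \cite{KO} and for the Brownian loop soup \cite{CFGK}. Correlation functions of loop models are related to conformal blocks in \cite{CJSW,Full}. All these works use special structure of the model. Conformal invariance in the probabilistic sense is known for the Ising model \cite{CHI}, and has recently been obtained for the four-state Potts model \cite{ADHLM} and for random-cluster interfaces \cite{OAI}.

{\bf SLE and CLE.} The idea of detecting $T$ with a small slit is due to Friedrich and Werner \cite{FW}. That of using the spin-two mode of a small hole is due to Doyon, Riva and Cardy \cite{DRC}. Doyon \cite{D2} applied the latter to CLE under several hypotheses, leaving the identification of the central charge open. The relation between $\kappa$ and $c$ is familiar from SLE martingales \cite{BB}. The SLE loop measure carries Virasoro representations with an indefinite Hermitian form \cite{BJ,GQW}, and we use the variational formula of these works.

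\subsection{Organization of the paper}

Section \ref{s2} sets up the hypotheses and the Hilbert space. Section \ref{s3} contains the general theorems. Sections \ref{s4} and \ref{s5} apply them to lattice models and to CLE, and Section \ref{s6} lists some open questions. A lemma of potential theory is proved in the appendix.

\section{Conformal systems}\label{s2}

\subsection{Observables and hypotheses}

We treat two cases together. In the {\em bulk case} the reference domain is $D_0=\C$, and $q$ ranges over $\C\setminus\{0\}$. In the {\em boundary case} it is the upper half-plane $D_0=\uH$, and $q>0$. We write $\theta(z)=1/\bar z$.

For $0\le a<b\le\infty$ we are given a complex vector space $\cA(a,b)$ with a conjugation and a unit $1$. Its elements are the observables supported in a compact subset of $D_0\cap\{a<|z|<b\}$. These spaces increase with the annulus, and each element of $\cA(a,b)$ lies in some $\cA(a',b')$ with $a<a'<b'<b$. Observables in disjoint annuli have a commutative and associative product.

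The maps $z\mapsto qz$ and $\theta$ act linearly on observables. So do the conformal maps of the annulus that are near the identity; in the boundary case these must be real on the real axis. The action $X\mapsto g\cdot X$ respects composition, restriction, products and conjugation. We put
\[
 U_qX=(z\mapsto qz)\cdot X,\qquad \Theta X=\overline{\theta\cdot X},\qquad \cP=\cA(0,1).
\]
A function of $g$ is called {\em smooth} if it has bounded derivatives of every order near the identity, for the supremum norm on the annulus.

In the bulk case, a {\em domain} is a simply connected $D\subsetneq\C$ containing the closed unit disk $\overline\uD$. We let $g_D(z)=z+O(z^2)$ map it conformally onto a disk $R_D\uD$. In the boundary case, a domain is a simply connected $D\subset\uH$ containing $\uH\cap R\uD$ for some $R>1$. We let $g_D(z)=z+O(z^3)$ map it onto $\uH$, and extend $g_D$ to $R\uD$ by reflection. In both cases we put
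\[
 S_D=\{g_D,0\},\qquad g_{D,q}(z)=g_D(qz)/q ,
\]
where $\{\cdot,\cdot\}$ is the Schwarzian derivative. By Koebe's theorem, $S_D$ is bounded and $g_{D,q}\to{\rm id}$ as $q\to0$, uniformly in $D$. In the boundary case $-S_D/6$ is the half-plane capacity of $\theta(\uH\setminus D)$, so that $S_D\ne0$ unless $D=\uH$.

Finally, we are given linear functionals $\bra\cdot\ket$ on $\cA(0,\infty)$ and $\bra\cdot\ket_D$ on $\cP$. They commute with conjugation and take the value $1$ on the unit.

\begin{defi}
These data form a {\em positive conformal system} if the following four conditions hold.
\end{defi}

\noindent{\bf (H1) Differentiability.} For $X$ and $Y$ in disjoint annuli, $g\mapsto\bra(g\cdot X)Y\ket$ is smooth. Under each functional $X\mapsto\bra(g\cdot X)Y\ket$ we have
\[
 (z+tz^{n+1})\cdot X=X+t\,\ell_nX+\bar t\,\bar\ell_nX+o(t),
\]
where $\ell_n$ and $\bar\ell_n$ are derivations preserving each $\cA(a,b)$. In the bulk case $\bar\ell_nX=\overline{\ell_n\bar X}$. In the boundary case $t$ is real; we call the whole variation $\ell_n$ and set $\bar\ell_n=0$. These operators obey the relations of the vector fields that they represent:
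\begin{equation}\label{witt}
\begin{gathered}
 {}[\ell_m,\ell_n]=(m-n)\ell_{m+n},\qquad [\ell_m,\bar\ell_n]=0,\\
 \ell_nU_q=q^nU_q\ell_n,\qquad \Theta\ell_n=-\ell_{-n}\Theta .
\end{gathered}
\end{equation}

\noindent{\bf (H2) Conformal invariance.} The functional $\bra\cdot\ket$ is invariant under $U_q$, under $\theta$, and under M\"obius maps near the identity (real ones in the boundary case). For $X\in\cP$ and small $q$,
\[
 \bra U_qX\ket_D=\begin{cases}\bra g_{D,q}\cdot X\ket&\text{(boundary)},\\ \bra g_{D,q}\cdot X\ket_{(R_D/|q|)\uD}&\text{(bulk)}.\end{cases}
\]
In the bulk case, $g\mapsto\bra g\cdot X\ket_{R\uD}$ is smooth. As $R\to\infty$ it tends to $\bra g\cdot X\ket$ with all derivatives, uniformly near the identity.

\medskip\noindent{\bf (H3) Reflection positivity.} $\bra\Theta X\;X\ket\ge0$ for all $X\in\cP$.

\medskip\noindent{\bf (H4) Clustering and growth.} For $X,Y\in\cP$ we have $\bra\Theta Y\;U_rX\ket\to\bra\Theta Y\ket\bra X\ket$ as $r\to0$. For each $r\in(0,1)$ and $Z\in\cA(r,1)$ there is a $K<\infty$ such that, for all $X\in\cP$,
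\[
 \limsup_{N\to\infty}\big|\bra\Theta X\;Z\;U_rZ\cdots U_{r^{N-1}}Z\;U_{r^N}X\ket\big|^{1/N}\le K .
\]

\subsection{Primary fields}\label{ssprim}

The basic example is a finite family of real scalar fields $\phi_a$ with weights $h_a>0$, transforming by $g\cdot\phi_a(z)=|g'(z)|^{2h_a}\phi_a(g(z))$. Suppose that they have continuous, conformally covariant correlation functions $G_D$. As observables we take formal products of fields, integrated against smooth functions that are compactly supported on configurations of distinct points.

Then (H1) is automatic, because the derivatives fall on the test functions. For the same reason, the last part of (H2) follows from locally uniform convergence $G_{R\uD}\to G_\C$. The growth condition follows from
\begin{equation}\label{growth}
 |G_{D_0}(z_1,\dots,z_n)|\le C^n\prod_j d_j^{-2h_j},
\end{equation}
where $d_j$ is the distance from $z_j$ to the other points and to $\p D_0$. Indeed, the points of $U_{r^k}Z$ have $d_j\ge{\rm const}\cdot r^k$, and the resulting powers of $r$ cancel against the covariance factors.

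\subsection{The Hilbert space}

Let $\cH$ be the Hilbert space obtained from $\cP$ and the form $(X,Y)=\bra\Theta X\;Y\ket$. We use the same letter for an observable and its vector, and write $\Omega$ for the vector of $1$.

\begin{lemma}\label{lemH}
(a) For $|q|\le1$, $U_q$ extends to a contraction $q^{L_0}\bar q^{\bar L_0}$, where $L_0$ and $\bar L_0$ are commuting self-adjoint operators. In the bulk case $L_0-\bar L_0$ has integer spectrum; in the boundary case $\bar L_0=0$. The operator $L_0+\bar L_0$ is nonnegative, with kernel $\C\Omega$. On $\cP$ we have $L_0=\ell_0$, and $(\ell_nX,Y)=(X,\ell_{-n}Y)$ for $|n|\le1$.

(b) For $Z\in\cA(r,1)$, the map $M_ZX=Z\;U_rX$ extends to a bounded operator. Its adjoint is $M_{Z'}$, with $Z'=U_r\Theta Z$.
\end{lemma}

\proof (a) Invariance gives $(U_qX,Y)=(X,U_{\bar q}Y)$. Thus rotations are unitary, and $\|U_rX\|^2\le\|X\|\,\|U_{r^2}X\|$. We iterate this inequality. Since $\|U_sX\|$ stays bounded as $s\to0$ by (H4), we get $\|U_rX\|\le\|X\|$.

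The function $(U_qX,U_{q'}X)$ is smooth in $(q,q')$. Hence the semigroup is strongly continuous, and its generators agree with $\ell_0,\bar\ell_0$ on $\cP$. By clustering, $U_r$ tends to the projection onto $\Omega$ as $r\to0$. The last assertion follows from M\"obius invariance, which gives $\bra\ell_{-n}(\Theta X\;Y)\ket=0$ for $|n|\le1$, and from (\ref{witt}).

(b) Scale invariance gives $(Y,M_ZX)=(M_{Z'}Y,X)$ on $\cP$. The operator $A=M_{Z'}M_Z$ is again of the form $M_{Z''}$, with ratio $r^2$. Applying the Cauchy--Schwarz inequality $k$ times,
\[
 \|M_ZX\|^2=(X,AX)\le\|X\|^{2-2^{1-k}}\,(X,A^{2^k}X)^{2^{-k}} .
\]
By (H4), the upper limit of the right-hand side is at most $K\|X\|^2$.\eproof

\begin{lemma}\label{lemS}
Let $v\in\cH$ and $a>0$. Suppose that $(v,U_rX)=O(r^a)$ as $r\to0$, for each $X\in\cP$. Then the spectral measure of $v$ for $L_0+\bar L_0$ is carried by $[a,\infty)$. In particular, $r^{-a}U_rv$ converges to the projection of $v$ onto the eigenspace of eigenvalue $a$.
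\end{lemma}

\proof Write $(v,U_rX)=\int r^x\,d\sigma(x)$, with $\sigma$ a finite complex measure on $[0,\infty)$. For ${\rm Re}\,\zeta<0$,
\[
 \int\frac{d\sigma(x)}{x-\zeta}=\int_0^1r^{-\zeta-1}(v,U_rX)\,dr .
\]
The right-hand side is holomorphic for ${\rm Re}\,\zeta<a$. By Stieltjes inversion, $\sigma$ vanishes on $[0,a)$. The vectors $X$ are dense, so the spectral projection of $v$ onto $[0,a)$ is zero.\eproof

Note that the lemma requires no uniformity in $X$.

\section{The stress-energy tensor}\label{s3}

Fix a positive conformal system, and let $c\in[0,\infty]$ be the least constant such that (\ref{key}) holds on $\cP$. If $c<\infty$, there is a unique $\tau\in\cH$ with
\begin{equation}\label{tau}
 (\tau,X)=\bra\ell_2X\ket,\qquad \|\tau\|^2=c/2,\qquad U_q\tau=q^2\tau .
\end{equation}
The last relation follows from (\ref{witt}). In the bulk case, conjugation is antiunitary on $\cH$. It gives a vector $\bar\tau$ of the same norm, which represents $\bra\bar\ell_2X\ket$.

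\subsection{Existence}

\begin{defi}
A domain $D$ is {\em normalizable} if there is a $B_D\in\cH$ such that $\bra X\ket_D=(B_D,X)$ for all $X\in\cP$.
\end{defi}

\begin{theorem}\label{thT}
If some domain with $S_D\neq0$ is normalizable, then $c<\infty$.

More generally, let $m$ be a finite complex measure on domains, with $s=\int S_D\,dm\ne0$. Suppose that $\int\bra X\ket_D\,dm=(B,X)$ for some $B\in\cH$ and all $X\in\cP$. Then $c<\infty$ and
\begin{equation}\label{onept}
 (B,\tau)=\frac c{12}\,s .
\end{equation}
\end{theorem}

\proof We first find a projection $B'$ of $B$ such that
\begin{equation}\label{asym}
 (B',U_rX)=r^2\,\frac s6\,\bra\ell_2X\ket+o(r^2)\qquad(X\in\cP).
\end{equation}
In the boundary case, $g_{D,r}(z)=z+r^2S_Dz^3/6+O(r^3)$ uniformly in $D$. By (H1) and (H2),
\[
 \bra U_rX\ket_D=\bra X\ket+r^2\,\frac{S_D}6\,\bra\ell_2X\ket+O(r^3).
\]
So we may take for $B'$ the component of $B$ orthogonal to $\Omega$.

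In the bulk case, let $B'$ be the component of $B$ with $L_0-\bar L_0=2$. Then
\[
 (B',U_rX)=\int dm(D)\int_0^{2\pi}\frac{d\alpha}{2\pi}\,e^{-2i\alpha}\,\Phi_{D,R_D/r}(re^{i\alpha}),
 \qquad \Phi_{D,R}(q)=\bra g_{D,q}\cdot X\ket_{R\uD}.
\]
At fixed $R$, expand $\Phi_{D,R}$ to second order in $q$ and $\bar q$. The angular integral selects the term in $q^2$, with an error $O(r^3)$ that is uniform in $D$ and in large $R$. Since $R_D/r\ge1/r\to\infty$, the coefficient of $q^2$ tends, uniformly in $D$, to that of $\bra g_{D,q}\cdot X\ket$.

Now $g_{D,q}$ is the map $z+q^2S_Dz^3/6+O(q^3)$ followed by a M\"obius map. By M\"obius invariance, the limiting coefficient is $S_D\bra\ell_2X\ket/6$. This proves (\ref{asym}).

By Lemma \ref{lemS}, $r^{-2}U_rB'$ converges in $\cH$. Its limit $B''$ is the projection of $B$ onto the eigenspace $(L_0,\bar L_0)=(2,0)$, and $(B'',X)=s\bra\ell_2X\ket/6$. Hence $c<\infty$ and $B''=\bar s\tau/6$. Finally, $(B,\tau)=(B'',\tau)=sc/12$.\eproof

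Equation (\ref{onept}) is the Schwarzian formula for the one-point average of $T$.

Normalizability cannot be dropped. Consider the Gaussian field with covariance $|z-z'|^{-4h}$. Restrict it to a disk, and transport it to all other domains by conformal maps. This gives a positive conformal system in the bulk case. Here $\bar L_0\ge h$ on $\Omega^\perp$, so there is no vector of weights $(2,0)$. Yet $\bra\ell_2(\phi(z)\phi(z'))\ket=h(z-z')^2|z-z'|^{-4h}$ is not zero. Thus $c=\infty$.

\subsection{The Virasoro algebra}

For a bounded Borel set $S\subset\mathbb R^2$, let $\cH_S$ be the corresponding spectral subspace of $(L_0,\bar L_0)$. Let $\cH_{\rm fin}$ be the union of these subspaces. We do not assume that the spectrum is discrete.

\begin{theorem}\label{thVir}
Suppose that $c<\infty$. Then there are operators $L_n$ $(n\in\mathbb Z)$ on $\cH_{\rm fin}$, with $L_0$ as above, such that $(L_nu,v)=(u,L_{-n}v)$,
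\[
 [L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\,\delta_{m+n,0},
\]
and
\begin{equation}\label{impl}
 (L_{-n}u,X)=(u,\ell_nX)\qquad(n\ge-1,\ u\in\cH_{\rm fin},\ X\in\cP).
\end{equation}
In the bulk case the same holds for the barred operators, with the same $c$, and the two families commute. Conversely, (\ref{impl}) implies $c<\infty$.
\end{theorem}

\proof The converse is the case $u=\Omega$, $n=2$ of (\ref{impl}). Assume now that $c<\infty$. Statements about barred operators will follow by conjugation.

{\em Step 1: the adjoint of $\ell_2$.} For $X\in\cP$, choose $r>0$ with $X\in\cA(r,1)$. Put $X\tau=r^{-2}M_X\tau$; by (\ref{tau}), this does not depend on $r$. For $Y\in\cP$ we have $M_X^*Y=U_r(\Theta X\;Y)$. Using (\ref{witt}) and $\bra\Theta Z\ket=\overline{\bra Z\ket}$, we get
\[
 (Y,X\tau)=\overline{\bra\ell_2(\Theta X\;Y)\ket}=-\bra\ell_{-2}(X\;\Theta Y)\ket=(\ell_2Y,X)-(Y,\ell_{-2}X).
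\]
Thus the vector
\[
 L_{-2}X:=\ell_{-2}X+X\tau
\]
satisfies $(Y,L_{-2}X)=(\ell_2Y,X)$.

{\em Step 2: spectral calculus.} Let $\Lambda$ be one of $\ell_0,\ell_{\pm1},\ell_2,L_{-2}$. Let $n$ be its index, and let $\Lambda^\dagger$ be the operator of index $-n$ in this list. We have $\Lambda U_q=q^nU_q\Lambda$; for $L_{-2}$ this follows by taking adjoints. For a bounded Borel function $f$ on $\mathbb R^2$, write $f_k=f(L_0+k,\bar L_0)$. Then
\begin{equation}\label{calc}
 (Y,f_n\Lambda X)=(\Lambda^\dagger Y,f_0X).
\end{equation}
Indeed, both sides are integrals of $f$ against finite complex measures carried by $\{x+y\ge-2\}$. These measures are also carried by $\{x-y\in\mathbb Z\}$ in the bulk case, and by $\{y=0\}$ in the boundary case. The two sides agree for $f=q^x\bar q^y$, and these Laplace--Fourier transforms determine the measures.

Let $\cD$ be the span of the vectors $f_0X$. By (\ref{calc}), the rule $\Lambda f_0X=f_n\Lambda X$ defines $\Lambda$ unambiguously on $\cD$, and $\Lambda$ and $\Lambda^\dagger$ remain formally adjoint there.

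{\em Step 3: the commutator.} In (\ref{calc}), take $\Lambda=\ell_2$ and let $f$ be the indicator of the point $(2,0)$. Then $f_2$ is the projection onto $\Omega$, so that $(L_{-2}Y,f_0X)=(Y,\Omega)(\tau,X)$. In the bulk case we may also take the indicator of $(0,2)$, for which $f_2=0$. Letting $X$ tend to $\tau$ or to $\bar\tau$, we find
\begin{equation}\label{L2tau}
 (L_{-2}Y,\tau)=\frac c2\,(Y,\Omega),\qquad (L_{-2}Y,\bar\tau)=0 .
\end{equation}
For $V\in\cP$, the Leibniz rule reads $\ell_2M_XV=M_{\ell_2X}V+r^2M_X\ell_2V$. Since $M_X^*Y\in\cP$, pairing with $Y$ gives
\[
 (L_{-2}Y,M_XV)=(Y,M_{\ell_2X}V)+r^2(L_{-2}M_X^*Y,V).
\]
Each term is continuous in $V\in\cH$. Taking $V=r^{-2}\tau$ and using (\ref{L2tau}),
\[
 (L_{-2}Y,X\tau)=(Y,(\ell_2X)\tau)+\frac c2\,(Y,X).
\]
We add to this the identity $(L_{-2}Y,\ell_{-2}X)=(Y,(\ell_{-2}\ell_2+4\ell_0)X)$, and obtain
\begin{equation}\label{comm}
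 (L_{-2}Y,L_{-2}X)=(\ell_2Y,\ell_2X)+\big(Y,(4\ell_0+c/2)X\big).
\end{equation}
In the same way, $V=r^{-2}\bar\tau$ gives $(L_{-2}Y,\bar L_{-2}X)=(\bar\ell_2Y,\ell_2X)$. Lemma \ref{lemH} gives
\[
 (\ell_{-1}Y,\ell_{-1}X)=(\ell_1Y,\ell_1X)+2(Y,\ell_0X).
\]
These three quadratic identities extend to $\cD$ as in Step 2: replace $X$ by $U_qX$ and compare the measures.

{\em Step 4: extension to $\cH_{\rm fin}$.} Let $\Lambda=\ell_n$ with $n=1$ or $2$. Suppose that $\Lambda$ is bounded on $\cD\cap\cH_S$, which is dense in $\cH_S$. By the quadratic identity, $\Lambda^\dagger$ is bounded there too. Now $\Lambda$ maps $\cD\cap\cH_{S+(n,0)}$ into $\cH_S$, so by adjointness it is bounded on $\cD\cap\cH_{S+(n,0)}$.

For any bounded $S$, the space $\cH_{S-(kn,0)}$ is zero when $k$ is large. By induction, $\Lambda$ and $\Lambda^\dagger$ extend boundedly to every $\cH_S$. This defines $L_{\pm1}$ and $L_{\pm2}$ on $\cH_{\rm fin}$.

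The operators $\ell_1$ and $\ell_2$ preserve $\cD$. Their iterated commutators, suitably normalized, act by $f_0X\mapsto f_n\ell_nX$, and they extend to operators $L_n$ for $n\ge3$. Let $L_{-n}$ be their adjoints. Then (\ref{impl}) holds. The commutation relations hold for $m,n\ge-1$ by (\ref{witt}), and for $m,n\le1$ by adjunction.

{\em Step 5: the remaining relations.} For $m,n\ge1$, let
\[
 C_{m,n}=[L_m,L_{-n}]-(m+n)L_{m-n}-\frac c{12}(m^3-m)\,\delta_{m,n}.
\]
We know that $C_{m,1}=C_{1,n}=0$, and (\ref{comm}) says that $C_{2,2}=0$. All commutators with $L_1$ are known, so the Jacobi identity gives
\[
 [L_1,C_{m,n}]=(1-m)C_{m+1,n}+(1+n)C_{m,n-1}\qquad(m,n\ge2).
\]
Since $C_{m,n}^*=C_{n,m}$, induction on $m+n$ shows that all the $C_{m,n}$ vanish.

Finally, $[L_m,\bar L_n]=0$ if $m,n\ge-1$ or $m,n\le1$. By Step 3 and adjunction, it also vanishes for $(m,n)=\pm(2,-2)$. This covers a set of generators of the two algebras.\eproof

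\subsection{Ward identities and null vectors}

Suppose that $c<\infty$. We define insertions of $T$ by the series
\[
 \bra T(w_1)\cdots T(w_k)\,X\ket=\sum_{n_1,\dots,n_k}\;\prod_jw_j^{-n_j-2}\;(L_{-n_k}\cdots L_{-n_1}\Omega,X).
\]
Put $\Delta_w=\sum_{n\ge-1}w^{-n-2}\ell_n$. Since $L_{-n}\Omega=0$ for $n\le1$, we may restrict the first insertion to its modes $n\ge-1$. We commute these through the other insertions and apply (\ref{impl}). Writing $T_j=T(w_j)$, this gives the Ward identity
\begin{equation}\label{ward}
\begin{aligned}
 \Big\bra T(w)\prod_jT_j\,X\Big\ket={}&\Big\bra\prod_jT_j\,\Delta_wX\Big\ket+\sum_i\frac{c/2}{(w-w_i)^4}\Big\bra\prod_{j\ne i}T_j\,X\Big\ket\\
 &+\sum_i\Big(\frac2{(w-w_i)^2}+\frac{\p_{w_i}}{w-w_i}\Big)\Big\bra\prod_jT_j\,X\Big\ket .
\end{aligned}
\end{equation}
In the bulk case $\Delta_w$ is the variation along the vector field $\p_z/(w-z)$, that is, the global holomorphic derivative of \cite{D}. In the boundary case, on a product of primary fields,
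\begin{equation}\label{images}
 \Delta_w=\sum_j\Big(\frac{h_j}{(w-z_j)^2}+\frac{\p_{z_j}}{w-z_j}+\frac{h_j}{(w-\bar z_j)^2}+\frac{\p_{\bar z_j}}{w-\bar z_j}\Big).
\end{equation}
Then (\ref{ward}) is the Ward identity with Cardy's boundary condition, called the extended Ward identity in \cite{D}. In the bulk case the terms at $\bar z_j$ are absent.

The vectors $L_{-n}\Omega$ are orthogonal, with squared norms $c(n^3-n)/12$. Hence
\begin{equation}\label{Tbound}
 |\bra T(w)X\ket|^2\le\frac{c/2}{(|w|^2-1)^4}\,\|X\|^2\qquad(|w|>1).
\end{equation}

\begin{corol}\label{corBPZ}
Suppose that $c<\infty$. Then either $c\ge1$, or $c=1-6/(m(m+1))$ for an integer $m\ge2$.

Suppose further that the system contains primary fields with a nonzero correlation function $G=\bra\phi_1(z_1)\cdots\phi_n(z_n)\ket$, $n\ge1$. Then $c\ge1/2$. If $c<1$, each $h_j$ is one of the numbers
\[
 \frac{((m+1)r-ms)^2-1}{4m(m+1)},\qquad 1\le r\le m-1,\quad 1\le s\le m,
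\]
and $G$ satisfies all the null-vector equations of \cite{BPZ} at each point, as a distribution.
\end{corol}

\proof The module generated by $\Omega$ is unitary, so it is the irreducible module $L(c,0)$. The first assertion is then the theorem of \cite{FQS}. If $c=0$, then $\Delta_wG=0$ by (\ref{Tbound}), and the double pole at $z_1$ gives $G=0$. Hence $c\ge1/2$.

Let $c<1$. By (\ref{ward}), the insertions of $T$ into $G$ are rational in the $w_i$, with coefficients obtained from $G$ by differential operators. By the commutation relations, they are symmetric in the $w_i$. Contour integrals around $z_1$ then define the insertion at $z_1$ of any vector of the Verma module of weight $h_1$. Let $M$ be the quotient of this module by the vectors whose insertion vanishes in the presence of any number of $T$'s. It is a nonzero highest-weight module.

Let $u$ belong to the maximal ideal of the universal Virasoro vertex algebra. Its field $Y(u,w)$ is a normally ordered polynomial in $T$ and its derivatives, and it vanishes on $L(c,0)$. So any of our rational functions that contains $Y(u,w)$ has zero expansion at $w=\infty$, and is zero. Taking contour integrals around $z_1$, we see that $Y(u,w)$ vanishes on $M$.

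Hence $M$ is a module for the simple vertex algebra $L(c,0)$. By \cite{Wa}, such a module is a direct sum of irreducible modules with the listed weights. Therefore $M$ is irreducible, $h_1$ is in the list, and every singular vector inserts to zero. The same argument applies at the other points.\eproof

\subsection{The conformal anomaly}

Consider the boundary case. Write
\[
 \log\frac{g_D(z)-g_D(z')}{z-z'}=\sum_{k,l\ge0}\gamma_{kl}\,z^kz'^l,\qquad \Gamma_D=\big(\sqrt{kl}\,\gamma_{kl}\big)_{k,l\ge1}.
\]
The map $g_D$ is univalent on a disk of radius greater than $1$. By Grunsky's inequalities, $\Gamma_D$ is of trace class and has norm less than $1$.

\begin{theorem}\label{thAn}
If $D,D'\ne\uH$ are normalizable, then
\[
 (B_{D'},B_D)=\det(1-\Gamma_{D'}\Gamma_D)^{-c/2}.
\]
\end{theorem}

\proof We have $c<\infty$ by Theorem \ref{thT}. To any finite order at $0$, $g_D$ is a composition of flows of the fields $z^{k+1}\p_z$, $k\ge2$. Let $P=\prod_ke^{t_kL_k}$ be the corresponding ordered product, and let $B_n$ be the component of $P^*\Omega$ of level $n$. By (H1), (H2) and (\ref{impl}),
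\[
 (B_D,U_rX)=\sum_{n\le N}r^n(B_n,X)+O(r^{N+1}).
\]
Applying Lemma \ref{lemS} to $B_D-\sum_{n\le N}B_n$ for every $N$, we get $B_D=\sum_nB_n$. Hence
\[
 (B_{D'},U_rB_D)=\sum_nr^n(B'_n,B_n)=:Z_c(r).
\]
The coefficients are polynomials in $c$ that depend only on the two maps. On a tensor product of modules, $P$ acts as $P\otimes P$. So $Z_c=Z_1^c$ as a formal series, first for positive integers $c$ and then for all $c$.

We compute $Z_1$ in the Fock space of a current with $[a_k,a_{-l}]=k\delta_{kl}$. There $P$ acts on the current by the change of coordinate $g_D$. By Wick's theorem, $P^*\Omega=\exp(\frac12\sum_{k,l\ge1}\gamma_{kl}a_{-k}a_{-l})\Omega$. The overlap formula for Gaussian vectors gives
\[
 Z_1(r)=\det(1-\Gamma_{D'}\,r^{\mathsf N}\Gamma_D\,r^{\mathsf N})^{-1/2},\qquad \mathsf N={\rm diag}(1,2,\dots).
\]
The determinant is holomorphic and nonzero for $|r|\le1$, so we may set $r=1$.\eproof

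\section{Applications to lattice models}\label{s4}

\subsection{Statement}

Consider spins in a finite set on the lattice $\delta\mathbb Z^2$, with energy $\sum_{x\sim y}J(\sigma_x,\sigma_y)$. The function $J$ is real and symmetric, and otherwise arbitrary. Fix a spin value $s_0$ and normalize $J(s_0,s_0)=0$. For a polygonal Jordan domain $D$, let $Z_\delta(D)$ and ${\bf P}_{D,\delta}$ be the partition function and the Gibbs measure with all spins outside $D$ frozen to $s_0$.

A lattice field $\phi_{a,\delta}(z)$ is a real function of the spins within a bounded number of steps of the site nearest to $z$. It is required to be invariant under the lattice symmetries fixing that site, and it may depend on $\delta$ in any way. We consider finitely many fields. Let $Q$ be the square $(-1,1)^2$. We assume the following.

\medskip\noindent{\bf (L1) Conformal invariance.} The correlation functions of the fields under ${\bf P}_{D,\delta}$ converge locally uniformly as $\delta\to0$. The limits $G_D$ are continuous, and conformally covariant with weights $h_a>0$.

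\medskip\noindent{\bf (L2) Mixing.} There is a function $\eta$ with values in $[0,\infty]$ and $\eta(t)\to0$ as $t\to0$, such that for $x\in\overline Q$ and $r<R$,
\[
 \limsup_{\delta\to0}\ \sup_{E,E'}\left|\frac{{\bf P}_{Q,\delta}(E\cap E')}{{\bf P}_{Q,\delta}(E)\,{\bf P}_{Q,\delta}(E')}-1\right|\le\eta(r/R).
\]
Here $E$ and $E'$ are events of positive probability, depending respectively on the spins inside $B(x,r)$ and outside $B(x,R)$.

\medskip\noindent{\bf (L3) Normalization.} There is a $C$ such that, for $B(z,r)\subset Q$,
\[
 \limsup_{\delta\to0}\big\|{\bf E}[\phi_{a,\delta}(z)\mid\text{spins outside }B(z,r)]\big\|_\infty\le Cr^{-2h_a}.
\]

The last two conditions are a priori estimates of the kind supplied by crossing inequalities and monotonicity. We define $G_D$ on all other proper simply connected domains by covariance.

Let $f:Q\to\uH$ be the conformal map that sends the left half of $Q$ onto $\uH\cap\uD$, with $f(-1)=0$. It conjugates the reflection $z\mapsto z^*=-\bar z$ to $\theta$. A {\em notch} is a compact set $K\subset\overline Q\cap\{{\rm Re}\,z>0\}$ such that $Q\setminus K$ is a polygonal Jordan domain different from $Q$.

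\begin{theorem}\label{thLat}
Assume (L1)--(L3).
\begin{itemize}
\item[A.] The half-plane limit is a positive conformal system, and its constant $c_b$ in (\ref{key}) is finite. Thus Theorem \ref{thVir}, the Ward identities (\ref{ward})--(\ref{images}) and Corollary \ref{corBPZ} hold, with central charge $c_b$. For every notch $K$,
\begin{equation}\label{ratio}
 \liminf_{\delta\to0}\frac{Z_\delta(Q)\,Z_\delta(Q\setminus(K\cup K^*))}{Z_\delta(Q\setminus K)\,Z_\delta(Q\setminus K^*)}\ \ge\ \det\big(1-\Gamma_{f(Q\setminus K)}^2\big)^{-c_b/2}.
\end{equation}
\item[B.] The plane limit $G_\C=\lim_{R\to\infty}G_{RQ}$ exists. If it is M\"obius covariant, then it is a positive conformal system with $c\le c_b$. It then carries two commuting unitary representations of the Virasoro algebra.
\end{itemize}
\end{theorem}

The ratio in (\ref{ratio}) is the boundary analogue of the inverse of the relative partition function of \cite{D}.

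\subsection{Proof of part A}

Hypotheses (H1) and (H2) follow from (L1), from the reflection symmetry of the model, and from Subsection \ref{ssprim}. Given the spins on the imaginary axis, the two halves of $Q$ are independent and their laws are mirror images. Hence ${\bf E}_{Q,\delta}[\overline{Y^*}\,Y]\ge0$ for every function $Y$ of the left half. In the limit this gives (H3).

Let $z_1,\dots,z_n\in Q$, and let $d_j$ be the distance from $z_j$ to the other points and to $\p Q$. Condition on the spins outside the balls $B(z_j,d_j/3)$. The fields become independent, so (L3) gives (\ref{growth}) on $Q$. Koebe's theorem transfers this bound to $\uH$.

The same conditioning gives clustering. Consider a product of fields at fixed points of the half-disk, apply $U_r$, and transport the result to $Q$. After conditioning, it becomes a function of the spins within distance $O(r)$ of $-1$, bounded uniformly in small $r$. The fields outside the half-disk become a bounded function of the spins outside $B(-1,1/2)$. By (L2), the covariance of the two tends to $0$ with $r$. This proves (H4).

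Now let $K$ be a notch, and let $E$ be the event that all spins in $K$ equal $s_0$. Then
\[
 {\bf P}_{Q,\delta}(\,\cdot\mid E)={\bf P}_{Q\setminus K,\delta}.
\]
The ratio in (\ref{ratio}) is $\Xi_\delta={\bf P}_{Q,\delta}(E\cap E^*)/{\bf P}_{Q,\delta}(E)^2$. For $Y$ in the left half, the Cauchy--Schwarz inequality for the reflection form gives
\[
 \big|{\bf E}_{Q\setminus K,\delta}[Y]\big|^2\le\Xi_\delta\;{\bf E}_{Q,\delta}[\overline{Y^*}\,Y].
\]
If $\liminf\Xi_\delta<\infty$, it follows that $D=f(Q\setminus K)$ is normalizable, with $\|B_D\|^2\le\liminf\Xi_\delta$. By (L2), this is the case for a small enough notch at the point $1$. Since $S_D\ne0$, Theorem \ref{thT} gives $c_b<\infty$. Inequality (\ref{ratio}) follows from Theorem \ref{thAn} when its left-hand side is finite, and is trivial otherwise.\eproof

\subsection{Proof of part B}

For $\lambda<1$, the measure ${\bf P}_{\lambda Q,\delta}$ is ${\bf P}_{Q,\delta}$ conditioned on an event outside $B(0,\lambda)$. We replace the fields by their conditional expectations as above, apply (L2), and rescale. This shows that $G_{RQ}$ is locally uniformly Cauchy as $R\to\infty$. The limit satisfies (\ref{growth}), and it is clustering by (L2). By covariance and Koebe's theorem, the same limit is obtained along any sequence of simply connected domains exhausting $\C$. Under the assumption of M\"obius covariance, it remains only to prove (H3) and (\ref{key}).

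Let $X$ be a bulk observable in $\uD\setminus\{0\}$. Put
\[
 m_\ep(z)=i+\ep\,\frac{z-i}{1-i(1-\ep)z},\qquad N(z)=\frac{z-i}{1-iz}.
\]
The map $m_\ep$ is an automorphism of $\uD$, so it commutes with $\theta$. For small $\ep$, the observable $X_\ep=m_\ep\cdot X$ lies in the half-disk, within distance $O(\ep)$ of $i$. In the coordinate $\zeta=(z-i)/\ep$, the half-plane exhausts $\C$ and $X_\ep$ tends to $N\cdot X$. By M\"obius covariance of $G_\C$,
\[
 \bra\Theta X_\ep\;X_\ep\ket_\uH\ \longrightarrow\ \bra\Theta X\;X\ket_\C .
\]
This proves (H3).

Now apply (\ref{Tbound}) to $X_\ep$, with $w=i/(1-\ep)$, so that $|w|^2-1\sim2\ep$. In $\ep^2\Delta_w$, the terms of (\ref{images}) at the image points contribute $O(\ep)$. The other terms tend to the variation of $N\cdot X$ along $\p_\zeta/(i-\zeta)$. The pull-back of this vector field by $N$ is
\[
 \frac{(1-iz)^3}{4i}\,\p_z=\frac14\,z^3\p_z+(\text{a M\"obius vector field}).
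\]
Hence $\ep^2\bra T(w)X_\ep\ket_\uH\to\bra\ell_2X\ket_\C/4$. In the limit, (\ref{Tbound}) becomes (\ref{key}) with constant $c_b$.\eproof

\section{Applications to CLE}\label{s5}

\subsection{The loop system}

Let $8/3<\kappa<8$, and consider the nested CLE$_\kappa$ of \cite{Sh,SW}. Call a loop $\gamma$ {\em separating} if $0$ lies in a bounded component $D(\gamma)$ of its complement. Let $\rho(\gamma)$ be the conformal radius of $D(\gamma)$ seen from $0$. Write
\[
 \zeta\mapsto\zeta+b_0(\gamma)+b(\gamma)/\zeta+\cdots
\]
for the conformal map from $\{|\zeta|>\capa\gamma\}$ onto the unbounded component. For a separating loop in $\uD$, conjugating the inverse of this map by $\theta$ gives
\begin{equation}\label{Sb}
 \rho(\theta\gamma)=1/\capa\gamma,\qquad S_{D(\theta\gamma)}=6\,\overline{b(\gamma)} .
\end{equation}
We use the following known results.

\begin{itemize}
\item[(C1)] The whole-plane CLE$_\kappa$ is invariant under M\"obius maps and reflections \cite{KW,GMQ}.
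\item[(C2)] Given a separating loop $\gamma$ and the loops outside $D(\gamma)$, the loops in $D(\gamma)$ form a nested CLE$_\kappa$ there \cite{Sh,KW,GMQ}. For $\kappa>4$ it is enough to know this for loops of nonzero winding number about $0$. Any other separating loop becomes such a loop under a M\"obius map that fixes $0$ and sends a suitable rational point to $\infty$.
\item[(C3)] As $R\to\infty$, the CLE$_\kappa$ on $R\uD$ and on $\C$ can be coupled so that, with probability tending to $1$, they agree on a given compact set up to a conformal map tending to the identity \cite[Theorem A.1]{MWW}.
\item[(C4)] Let $\nu$ be the intensity measure of the loops of the whole-plane CLE$_\kappa$. Its image under taking outer boundaries is a positive multiple of the SLE loop measure $\mu$ of parameter $\min(\kappa,16/\kappa)$ \cite[Theorems 1.1 and 1.2]{ACSW}.
\item[(C5)] For bounded measurable $F$ supported on separating Jordan curves in a compact annulus,
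\[
 \p_t\Big|_{t=0}\int F\big((z+tz^3)^{-1}\gamma\big)\,d\mu(\gamma)=\frac{c_\kappa}2\int F\,b\,d\mu .
\]
This is the infinitesimal form \cite[Section 3]{GQW} of the restriction covariance of $\mu$ \cite{Zh}; see also \cite{BJ}. To match the constants, note that the Schwarzian of the map uniformizing the exterior of $\gamma$ is $6b/z^4+O(z^{-5})$, and that $c_{16/\kappa}=c_\kappa$.
\end{itemize}

Call a measurable function $F$ of a loop {\em admissible} if it has two properties. First, it is supported on separating loops contained in a fixed compact annulus. Second, $g\mapsto F(g^{-1}\gamma)$ is smooth on every larger annulus, with bounds uniform in $\gamma$. Put $A_F=\sum_\gamma F(\gamma)$. Let $\cA(a,b)$ be the algebra generated by the $A_F$ whose annulus lies in $\{a<|z|<b\}$. Maps act by $g\cdot A_F=A_{F\circ g^{-1}}$, and the functionals are the CLE expectations. We call this the {\em loop system}. We write $\ell_nA_F=A_{\ell_nF}$.

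\begin{lemma}\label{lemCLE}
The loop system satisfies (H1), (H2) and (H4) in the bulk case. Moreover, for $A_F,X\in\cP$,
\begin{equation}\label{markov}
 \bra\Theta A_F\;X\ket=\int\overline{F(\gamma)}\,\bra X\ket_{D(\theta\gamma)}\,d\nu(\gamma).
\end{equation}
\end{lemma}

\proof By (C2), the values of $-\log\rho$ on the separating loops form a renewal process. Let $N_I$ be the number of its points in a bounded interval $I$. Conditionally on the earlier points, each moment of $N_I$ is bounded in terms of the length of $I$ only. This also holds on any domain.

An observable, and each of its derivatives, is bounded by a polynomial in some $N_I$. Dominated convergence gives (H1). Conformal invariance of CLE and (C1) give the identities in (H2). The derivatives of $F$ are uniformly Lipschitz under conformal maps, so (C3) and the moment bounds give the convergence in (H2).

The factors $U_{r^k}Z$ in (H4) correspond to disjoint intervals $I$ of equal length. Successive conditioning therefore gives the growth bound. For clustering, condition on the first separating loop $\gamma$ contained in $\uD$ and on the loops outside $D(\gamma)$. This determines $\Theta Y$. By (C2) and (H2), the conditional expectation of $U_rX$ tends to $\bra X\ket$, and it is bounded in $L^2$. Finally, (\ref{markov}) is (C2) combined with invariance under $\theta$.\eproof

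\subsection{The central charge}

We say that a positive conformal system, in the bulk case, {\em has CLE$_\kappa$ interfaces} if it contains the loop system and (\ref{markov}) holds for all its observables $X\in\cP$. In words, each loop imposes the boundary condition of the system on the region inside it.

\begin{theorem}\label{thc}
A positive conformal system with CLE$_\kappa$ interfaces has $c=c_\kappa$. In particular, if $\kappa\ne4$, the weights and correlation functions of its primary fields are subject to the conclusions of Corollary \ref{corBPZ} for $c<1$.
\end{theorem}

\proof Let $\chi\ge0$ be smooth and nonzero, with compact support in $(0,1/5)$. Let $\chi_k$ be smooth functions with values in $[0,1]$, vanishing near $0$ and increasing to $1$ on $(0,\infty)$. On separating loops, define
\[
 F_\infty=\chi(\capa)\;\bar b,\qquad F_k=\chi_k(\rho)\,F_\infty .
\]
A separating loop lies in $\{\rho/4\le|z|\le4\capa\}$. So Lemma \ref{lemA} shows that $F_k$ is admissible, with $A_{F_k}\in\cP$. It also shows that $F_\infty$ and $\ell_2F_\infty$ are bounded. Their supports have finite $\nu$-measure, by (\ref{Sb}) and (C1).

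We claim that $\int F_\infty b\,d\nu=\int\chi(\capa)|b|^2d\nu$ is positive, the integral being over separating loops. If it were not, translation and scale invariance would give $b=0$ for almost every loop. By M\"obius invariance, the Schwarzian of the exterior map would then vanish at every rational exterior point. The outer boundary would be a circle, contrary to (C4).

Now apply Theorem \ref{thT}, with $B=A_{F_k}$ and with $m$ the image of $\overline{F_k}\,d\nu$ under $\gamma\mapsto D(\theta\gamma)$. Its hypothesis is (\ref{markov}). By (\ref{Sb}), $s=6\int\overline{F_kb}\,d\nu$, which is positive for large $k$. Hence $c<\infty$, and the complex conjugate of (\ref{onept}) reads
\[
 \int\ell_2F_k\,d\nu=(\tau,A_{F_k})=\frac c2\int F_k\,b\,d\nu .
\]
The maps $z+tz^3$ do not change $\rho$, so $\ell_2F_k=\chi_k(\rho)\,\ell_2F_\infty$. Letting $k\to\infty$,
\[
 \int\ell_2F_\infty\,d\nu=\frac c2\int F_\infty\,b\,d\nu .
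\]
The same limit taken in (C5) gives this identity with $\mu$ and $c_\kappa$ in place of $\nu$ and $c$. Both integrands depend only on the outer boundary. By (C4), $c=c_\kappa$.\eproof

\subsection{Quantization of $\kappa$}

We call the whole-plane CLE$_\kappa$ {\em reflection positive} if ${\bf E}[\overline{Y\circ\theta}\;Y]\ge0$ for every bounded measurable function $Y$ of the loops contained in $\uD$. By (C1), the circle may be replaced by a line.

\begin{theorem}\label{thkappa}
Let $8/3<\kappa<8$. If CLE$_\kappa$ is reflection positive, then
\[
 \kappa=4,\qquad\text{or}\quad\kappa=\frac{4m}{m+1}\ \ (m\ge3),\qquad\text{or}\quad\kappa=\frac{4(m+1)}m\ \ (m\ge2),
\]
with $m$ an integer. For $\kappa\ge4$, this condition is also sufficient.
\end{theorem}

The sufficiency, and nothing else in this paper, uses the preprint \cite[Theorem 1.1]{OAI}. That theorem states that, for $1\le n\le2$, the loops of the critical whole-plane random-cluster model on $\delta\mathbb Z^2$ with cluster weight $n^2$ converge in law to the nested CLE$_\kappa$, where $\kappa=4\pi/\arccos(-n/2)$.

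\medskip
\proof Reflection positivity extends to square-integrable $Y$, so it gives (H3) for the loop system. By Lemma \ref{lemCLE} and Theorem \ref{thc}, this system has $c=c_\kappa$. By Corollary \ref{corBPZ}, either $c_\kappa\ge1$ or $c_\kappa=1-6/(m(m+1))$. Solving for $\kappa$ gives the list.

For the converse we use the height representation of \cite{Pa}. If $\kappa=4(m+1)/m$, then $n=2\cos(\pi/(m+1))$ is the largest eigenvalue of the path with $m$ vertices. If $\kappa=4$, then $n=2$ is that of the $4$-cycle. Let $v$ be the positive eigenvector of the graph in question.

Take a bond configuration in a square box with wired boundary. Label each primal and each dual cluster by a vertex of the graph, so that neighboring clusters have adjacent labels, and fix the label of the boundary cluster. Give a factor $v_a$ to each primal or dual site of label $a$, and a factor $1/v_a$ to each open primal or dual edge of label $a$. By Euler's formula, the total weight is a constant times
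\[
 \prod_{\rm loops}\frac{v_{\rm inside}}{v_{\rm outside}} .
\]
Summing over the labels from the inside outwards gives a factor $n$ per loop. This is the critical random-cluster measure.

The diagonal of the box meets primal and dual edges only at their endpoints. Given the labels on the diagonal, the two sides are therefore independent, and their laws are mirror images. So the bond configuration is reflection positive across the diagonal. This passes to the infinite-volume measure, which is unique \cite{DST}. By \cite{OAI}, it then passes to bounded continuous functions of the macroscopic CLE loops in compact subsets of the open half-plane. These functions are dense in $L^2$, and the proof is complete.\eproof

The last passage to the limit does not depend on the model. Thus, whenever the interfaces of a reflection-positive lattice model converge to a whole-plane CLE$_\kappa$, the value of $\kappa$ is in the above list. For $\kappa\ge4$, the corresponding cluster weights are the Jones indices in $[1,4]$ \cite{Jo}.

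\section{Conclusions}\label{s6}

For reflection-positive systems, the stress-energy tensor need not be postulated. It is the component of weight two of the vector defined by a non-circular boundary. Its insertions are the conformal derivatives of \cite{D}, and its central charge is the best constant in (\ref{key}). For a lattice model with the estimates (L2) and (L3), a proof of conformal covariance on simply connected domains is therefore also a proof of Virasoro symmetry.

Several questions remain open. We have not shown that CLE$_\kappa$ is reflection positive at the values $\kappa=4m/(m+1)$. In part B of Theorem \ref{thLat}, we do not know whether M\"obius covariance of the plane limit follows from the other hypotheses. We also do not claim equality in (\ref{ratio}), or that $c=c_b$. One expects both only when the chosen fields detect all the critical degrees of freedom of the model. Finally, our method says nothing about models without reflection positivity.

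\appendix
\section{Smoothness of the capacity}

\begin{lemma}\label{lemA}
Let $U$ be a bounded disk or annulus, $U'\subset U$ a compact set, and $\ep>0$. For continua $\gamma\subset U'$ of diameter at least $\ep$, the functions $g\mapsto\capa(g\gamma)$ and $g\mapsto b(g\gamma)$ are smooth on $U$, uniformly in $\gamma$. If $U$ is an annulus about $0$ and $\gamma$ is separating, the same holds for $\rho(g\gamma)$. All this remains true with $g^{-1}$ in place of $g$.
\end{lemma}

\proof Fix a large $R$. Let $\mathcal E_\gamma$ be the Hilbert completion of the signed measures of finite energy on $\gamma$, for the norm
\[
 \|\sigma\|^2=\iint\log\frac R{|z-z'|}\,d\sigma(z)\,d\sigma(z').
\]
This energy dominates the Green energy of a fixed disk containing $\overline U$. Hence $|\int u\,d\sigma|\le C\|u\|_{C^1}\|\sigma\|$ for smooth $u$ defined on a fixed neighborhood of $U'$, with $C$ independent of $\gamma$. By Fourier expansion, smooth kernels therefore define bounded operators on $\mathcal E_\gamma$, uniformly in $\gamma$.

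Let $k_g$ be the operator with kernel $\log|(g(z)-g(z'))/(z-z')|$. It is smooth in $g$ and vanishes at the identity. Let $e\in\mathcal E_\gamma$ represent the total mass. Then $\|e\|^{-2}=\log(R/\capa\gamma)$, which is bounded above and below.

The energy of $g_*\sigma$ is $(\sigma,(1-k_g)\sigma)$. The equilibrium measure of $g\gamma$ has constant potential on $g\gamma$, so it minimizes this energy among signed measures of mass one. Its pull-back $\sigma_g$ therefore satisfies
\[
 \sigma_g=\frac{(1-k_g)^{-1}e}{(e,(1-k_g)^{-1}e)},\qquad \log\frac R{\capa(g\gamma)}=\frac1{(e,(1-k_g)^{-1}e)} .
\]
Moreover $2b(g\gamma)=\int g^2d\sigma_g-(\int g\,d\sigma_g)^2$. These expressions are smooth in $g$, with uniform bounds. The assertion about $\rho$ follows from $\rho(\gamma)=1/\capa(\theta\gamma)$. Finally, $g\mapsto g^{-1}$ is smooth once $U$ is shrunk slightly.\eproof

\begin{thebibliography}{99}
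\small
\bibitem{ACSW} M. Ang, G. Cai, X. Sun and B. Wu, SLE loop measure and Liouville quantum gravity, arXiv:2409.16547.
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, Conformal invariance of the planar four-state Potts model and its random-cluster representation, arXiv:2610.08507.
\bibitem{BB} M. Bauer and D. Bernard, Conformal transformations and the SLE partition function martingale, Ann. Henri Poincar\'e 5 (2004) 289.
\bibitem{BJ} G. Baverez and A. Jego, The CFT of SLE loop measures and the Kontsevich--Suhov conjecture, arXiv:2407.09080.
\bibitem{BPZ} A. A. Belavin, A. M. Polyakov and A. B. Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, Nucl. Phys. B 241 (1984) 333.
\bibitem{CJSW} G. Cai, S. Jin, X. Sun and B. Wu, Correlation functions of 2D critical models via a KPZ relation for conformal blocks, arXiv:2611.32485.
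\bibitem{CFGK} F. Camia, V. F. Foit, A. Gandolfi and M. Kleban, The Brownian loop soup stress-energy tensor, arXiv:2112.00074.
\bibitem{C84} J. Cardy, Conformal invariance and surface critical behavior, Nucl. Phys. B 240 (1984) 514.
\bibitem{CGS} D. Chelkak, A. Glazman and S. Smirnov, Discrete stress-energy tensor in the loop $O(n)$ model, arXiv:1604.06339.
\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, Ann. Math. 181 (2015) 1087.
\bibitem{D} B. Doyon, Calculus on manifolds of conformal maps and CFT, arXiv:1004.0138.
\bibitem{D2} B. Doyon, Conformal loop ensembles and the stress-energy tensor, arXiv:1209.1560.
\bibitem{DRC} B. Doyon, V. Riva and J. Cardy, Identification of the stress-energy tensor through conformal restriction in SLE and related processes, Commun. Math. Phys. 268 (2006) 687.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, Commun. Math. Phys. 349 (2017) 47.
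\bibitem{FFK} G. Felder, J. Fr\"ohlich and G. Keller, On the structure of unitary conformal field theory I, Commun. Math. Phys. 124 (1989) 417.
\bibitem{FQS} D. Friedan, Z. Qiu and S. Shenker, Phys. Rev. Lett. 52 (1984) 1575; Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, Commun. Math. Phys. 107 (1986) 535.
\bibitem{FW} R. Friedrich and W. Werner, Conformal restriction, highest-weight representations and SLE, Commun. Math. Phys. 243 (2003) 105.
\bibitem{Full} Full conformal field theory of two-dimensional critical loop models, preprint, arXiv:2612.13145.
\bibitem{GJ} J. Glimm and A. Jaffe, {\em Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.
\bibitem{GW} R. Goodman and N. R. Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, J. Funct. Anal. 63 (1985) 299.
\bibitem{GQW} M. Gordina, W. Qian and Y. Wang, Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra, arXiv:2407.09426.
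\bibitem{GMQ} E. Gwynne, J. Miller and W. Qian, Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$, arXiv:1811.00514.
\bibitem{HKV} C. Hongler, K. Kyt\"ol\"a and F. Viklund, Conformal field theory at the lattice level: discrete complex analysis and Virasoro structure, Commun. Math. Phys. 395 (2022) 1.
\bibitem{Jo} V. F. R. Jones, Index for subfactors, Invent. Math. 72 (1983) 1.
\bibitem{KW} A. Kemppainen and W. Werner, The nested simple conformal loop ensembles in the Riemann sphere, Probab. Theory Relat. Fields 165 (2016) 835.
\bibitem{KY} A. A. Kirillov and D. V. Yuriev, Representations of the Virasoro algebra by the orbit method, J. Geom. Phys. 5 (1988) 351.
\bibitem{Ko} S. K\"oster, Absence of stress energy tensor in CFT$_2$ models, arXiv:math-ph/0303053.
\bibitem{KO} A. Kupiainen and J. Oikarinen, Stress-energy in Liouville conformal field theory, arXiv:1911.05359.
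\bibitem{LM} M. L\"uscher and G. Mack, The energy momentum tensor of critical quantum field theories in $1+1$ dimensions, unpublished manuscript, 1976.
\bibitem{MWW} J. Miller, S. S. Watson and D. B. Wilson, The conformal loop ensemble nesting field, Probab. Theory Relat. Fields 163 (2015) 769.
\bibitem{OAI} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint, 5 October 2026, github.com/openai/math.
\bibitem{Pa} V. Pasquier, Two-dimensional critical systems labelled by Dynkin diagrams, Nucl. Phys. B 285 (1987) 162.
\bibitem{Sh} S. Sheffield, Exploration trees and conformal loop ensembles, Duke Math. J. 147 (2009) 79.
\bibitem{SW} S. Sheffield and W. Werner, Conformal loop ensembles: the Markovian characterization and the loop-soup construction, Ann. Math. 176 (2012) 1827.
\bibitem{Wa} W. Wang, Rationality of Virasoro vertex operator algebras, Int. Math. Res. Not. (1993) 197.
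\bibitem{Zh} D. Zhan, SLE loop measures, Probab. Theory Relat. Fields 179 (2021) 345.
\end{thebibliography}

\end{document}
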